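# Decoding Classical-Quantum Polar Codes in Quasi-Polynomial Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Polar codes reach the Holevo information of a classical-quantum channel. For mixed, non-commuting output states, however, the known implementations of their successive cancellation decoder have exponential size. We give a decoder with $N^{O(\log N/\log\log N)}$ gates and polynomially many qubits, where $N$ is the block length. We also prove that a block length polynomial in the inverse gap to capacity suffices. Hence every finite-dimensional classical-quantum channel can be used within $\epsilon$ of its Holevo capacity with $\mathrm{poly}(1/\epsilon)$ channel uses and $2^{O(\log^2(1/\epsilon)/\log\log(1/\epsilon))}$ gates. The decoder resembles the randomized rounding used in polar lattice quantization. With a lattice Gaussian constellation, the result extends to the thermal-noise bosonic channel. A decoder of size polynomial in $1/\epsilon$ is not obtained.

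## I. Introduction

The capacity of a channel with classical inputs and quantum outputs is its maximal Holevo information [2]. In general it is approached only by measuring many outputs collectively. Wilde and Guha [3] extended Arıkan's polar codes [4] to such classical-quantum (cq) channels. Their encoder is fast, but their successive cancellation (SC) decoder performs optimal binary tests on a space of exponential dimension. How to implement it efficiently was left open in [3] and studied further in [5]. A second question concerns the block length. Hirche and Reeb [6] proved that it is subexponential in the inverse gap to capacity, and obtained a polynomial bound only under a conjecture.

In this work, we answer the second question unconditionally, and we reduce the decoding complexity in the first from exponential to quasi-polynomial.

Our decoder resembles the polar lattice quantizer of Liu, Shi and Ling [1], which builds on the randomized rounding of [7], [8]. That quantizer does not search for the best codeword. Level by level, it draws each bit from a recursively computed posterior. The posterior belongs to a surrogate source, and the variational distance to the true source controls the loss.

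For quantum outputs, drawing from the posterior corresponds to the pretty good measurement, and our surrogate is a channel whose posteriors are bounded away from zero. The new difficulty is that this measurement involves the inverse square root of a state whose eigenvalues span an exponentially wide range. We overcome it by carrying the *logarithm* of that state through the recursion, and by updating the logarithm with well-conditioned operations only.

### A. Contributions

- **Block length.** For every binary-input cq channel, polar codes have gap to the symmetric Holevo information at most $N^{-\mu}$, where $\mu>0$ is universal (Theorem 1).
- **Decoder.** SC decoding can be performed with $N^{O(\log N/\log\log N)}$ gates on $\mathrm{poly}(N)$ qubits. No purity, symmetry or commutativity is assumed (Theorem 2).
- **Capacity.** Multilevel codes reach the Holevo capacity of any finite-dimensional cq channel, and of the thermal-noise bosonic channel, with polynomial gap and the above complexity (Theorems 3 and 4). For finite-dimensional channels and total block length $n$, circuits of size $\mathrm{poly}(n)$ achieve a gap of $2^{-\Omega(\sqrt{\log n\log\log n})}$ (Corollary 1).

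### B. Relation to Prior Works

Efficient decoders are known when the outputs commute, which covers the use of polar codes on Pauli and erasure channels [9]. For pure output states, belief propagation with quantum messages [10] leads to efficient decoders, including for polar codes [11]. Its extension to mixed states [12] measures during the recursion and generally loses rate. The general algorithm for the pretty good measurement [13] has a cost polynomial in a dimension or a condition number, both of which are exponential in $N$ here.

Concatenation [14] with a brute-force inner decoder reaches any fixed rate below capacity in polynomial time. Its cost is exponential in the inner block length, so its gap decreases only as an inverse power of $\log n$. To our knowledge, no earlier decoder for general mixed-state channels has size subexponential in every power of $1/\epsilon$. Constellations and polar codes for the thermal-noise channel appear in [15], without an efficient receiver.

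Polynomial block length for classical channels is proved in [16]. Our proof follows the local polarization method of [17], applied to two polarization steps at a time. The decoder uses quantum singular value transformation [18]. It also relies on a principle from numerical linear algebra [19]: a well-conditioned matrix, scaled on both sides by an ill-conditioned diagonal one, still determines its eigenvalues to high relative accuracy.

### C. Outline of the Paper

Section II collects the tools. Section III bounds the block length, and Section IV constructs the decoder. Sections V and VI apply them to finite-dimensional and bosonic channels. Section VII concludes, and the longer proofs are in the appendices.

### D. Notations

We write $\log$ for the binary logarithm and $\ln$ for the natural one. The von Neumann entropy is $S(\rho)$, the operator norm is $\|\cdot\|$, and $\mathbb V(\rho,\rho')=\frac12\|\rho-\rho'\|_1$. Inequalities between operators refer to the positive semidefinite order. The size of a circuit is its number of one- and two-qubit gates.

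The block length $N$ is a sufficiently large power of two, and $\mathrm{poly}(N)$ denotes $N^{C}$ for an absolute constant $C$. Throughout,
$$\eta=N^{-5}.$$

## II. Background

### A. Classical-quantum polar codes

A binary cq channel $W$ is a pair of density operators $\rho_0,\rho_1$. Let $I=I(W)$ be its Holevo information for a uniform input, and put
$$H=1-I,\qquad Z=\|\sqrt{\rho_0}\sqrt{\rho_1}\|_1,\qquad T=\mathbb V(\rho_0,\rho_1).$$
The following bounds hold in every dimension:
$$1-Z\le T\le\sqrt{1-Z^2},\qquad T^2/2\le I\le T,\qquad H\le 2Z. \tag{1}$$
The first pair is from [20]. The second consists of Pinsker's inequality and a bound from [21]. The last follows from $I\ge\log\frac{2}{1+Z}$ [3]. Together they give $Z^2\le2H$.

Let $\ell$ be a power of two and $G_\ell$ the polar generator matrix. The $i$-th synthetic channel $W_\ell^{(i)}$ maps $v\in\{0,1\}$ to
$$2^{-(\ell-1)}\sum_{u\in\{0,1\}^\ell:\,u^i=v}|u^{1:i-1}\rangle\langle u^{1:i-1}|\otimes\rho_{x^1}\otimes\cdots\otimes\rho_{x^\ell},\qquad x=uG_\ell. \tag{2}$$
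For $\ell=2$ the two channels are written $W^-$ and $W^+$. It is shown in [3] that
$$I(W^-)+I(W^+)=2I,\qquad Z(W^+)=Z^2,\qquad Z(W^-)\le2Z. \tag{3}$$
The outputs of $W^-$ differ by $\frac12(\rho_0-\rho_1)^{\otimes2}$, so $T(W^-)=T^2$.

If $N=\ell_1\cdots\ell_K$, then $W_N^{(i)}$ is obtained by applying (2) successively with lengths $\ell_1,\dots,\ell_K$. This identification only reorders the quantum outputs and applies an invertible linear map to the classical ones.

We use the quantum union bound [22]. If projective tests $P_1,\dots,P_m$ are applied in sequence to a state $\rho$, they all pass with probability at least $1-4\sum_j\mathrm{Tr}[(1-P_j)\rho]$.

### B. Block encodings

A unitary $U$ acting on a system and $a$ ancilla qubits is an *$\alpha$-encoding of $X$ with error $\varepsilon$* if $\|\alpha\langle0^a|U|0^a\rangle-X\|\le\varepsilon$. The normalization $\alpha$ can always be increased.

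Encodings can be combined as follows [18]. Adjoints are obtained by inverting $U$. Products and tensor products multiply the normalizations and add the ancilla counts. A linear combination $\sum_jb_jX_j$ has normalization $\sum_j|b_j|\alpha_j$; it reuses the ancillas and adds an index register.

We also need the following result [18]. Let $U$ be an exact $\alpha$-encoding of a Hermitian $X$. Let $p$ be an even or odd real polynomial of degree $m$, with $|p|\le1$ on $[-1,1]$. Then $p(X/\alpha)$ has an exact $1$-encoding that uses $m$ calls to $U^{\pm1}$, $O(m(a+1))$ other gates and $O(1)$ further ancillas.

**Lemma 1.** Let $X$ be Hermitian with $\|X\|\le\alpha\le\mathrm{poly}(N)$. Suppose that it is given by an $\alpha$-encoding with error $\varepsilon$ and $\mathrm{poly}(N)$ ancillas. Then the following can be constructed:

(a) $\mathrm{poly}(N)$-encodings of $(1+e^{\pm X})^{-1/2}$;

(b) a $\mathrm{poly}(N)$-encoding of $X^{-1}$, if $X\ge\eta$;

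(c) a $(1+2\eta)$-encoding of $X$, if $\|X\|\le1$.

Each uses $\mathrm{poly}(N)$ calls and other gates, and $O(1)$ further ancillas. Each has error $\mathrm{poly}(N)(\varepsilon+2^{-N})$.

The proof is in Appendix A. Part (c) prevents normalizations from growing along a recursion. The linear dependence on $\varepsilon$ does the same for the required precision.

### C. Lattice Gaussian distribution

The distribution $D_{\zeta\mathbb Z,s}$ gives the point $x\in\zeta\mathbb Z$ a probability proportional to $e^{-x^2/2s^2}$. It is subgaussian with variance proxy $s^2$.

Add to it independent Gaussian noise of variance $s'^2$, and put $\tilde s^2=s^2s'^2/(s^2+s'^2)$. By the flatness factor bounds of [23] and [1, Proposition 1 and Lemma 1], for small $\zeta$ the sum is within variational distance
$$8\exp(-2\pi^2\tilde s^2/\zeta^2) \tag{4}$$
of the centered Gaussian of variance $s^2+s'^2$.

## III. Polarization at Polynomial Block Length

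**Theorem 1.** There are universal constants $\mu\in(0,1/8]$, $\beta>0$ and $N_0$ such that, for every binary cq channel $W$ and every $N\ge N_0$,
$$\frac1N\Big|\big\{i:\ Z(W_N^{(i)})\le2^{-N^\beta}\big\}\Big|\ \ge\ I(W)-N^{-\mu}.$$

The proof is in Appendix B.

*Remark 1.* For a single step, (1) and (3) give only $H(W^+)\le4H$, which yields no contraction near $H=0$. Two steps give $H(W^{++})\le8H^2$. This is why no sharp information-combining inequality is needed.

## IV. Randomized Rounding with Quantum Outputs

### A. The posterior operator

Consider a binary cq channel whose average output is positive definite. Put
$$\sigma=\frac{\rho_0+\rho_1}2,\qquad D=\frac{\rho_0-\rho_1}2,\qquad \Delta=\sigma^{-1/2}D\sigma^{-1/2}.$$
Then $\|\Delta\|\le1$ and
$$\rho_x=\sigma^{1/2}\big(1+(-1)^x\Delta\big)\sigma^{1/2}. \tag{5}$$
If the outputs commute, $(1\pm\Delta)/2$ are the posterior probabilities of the input, and measuring these two effects is exactly randomized rounding. In general they form the pretty good measurement. The next bound is a special case of [24].

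**Lemma 2.** For a uniform input, this measurement errs with probability at most $1-T$.

*Proof.* The error probability is $\frac12(1-\mathrm{Tr}\,D\Delta)$. By Hölder's inequality,
$$T=\|D\|_1\le\|\sigma^{1/4}\|_4^2\,\|\sigma^{-1/4}D\sigma^{-1/4}\|_2=(\mathrm{Tr}\,D\Delta)^{1/2}.$$
The error probability is therefore at most $(1-T^2)/2\le1-T$. ∎

We represent a channel by encodings of the two operators $\ln\sigma$ and $\Delta$. Both will have polynomially bounded norm, even when $\sigma$ has exponentially small eigenvalues.

### B. One stage of the recursion

Consider the transform (2) with $\ell\le\log N$. Define the density operator
$$\Sigma=2^{-(i-1)}\,1\otimes\sigma^{\otimes\ell},$$
where the identity acts on the register holding $u^{1:i-1}$. By (5), the output (2) equals $\Sigma^{1/2}E_v\Sigma^{1/2}$, where
$$E_v=2^{-(\ell-i)}\sum_{u:\,u^i=v}|u^{1:i-1}\rangle\langle u^{1:i-1}|\otimes\bigotimes_{k=1}^\ell\big(1+(-1)^{x^k}\Delta\big). \tag{6}$$
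This is the classical SC formula, evaluated at $\ell$ commuting copies of $\Delta$. It satisfies $0\le E_v\le2^\ell\le N$.

We replace the synthetic channel by the *surrogate* with outputs
$$\rho_v'=(1-\eta)\,\Sigma^{1/2}E_v\Sigma^{1/2}+\eta\,\Sigma. \tag{7}$$
Each output moves by at most $\eta$ in variational distance. Put
$$E=\eta+(1-\eta)\frac{E_0+E_1}2,\qquad F=(1-\eta)\frac{E_0-E_1}2.$$
Then $\eta\le E\le N$. The two operators that represent the surrogate are determined by
$$\sigma'=\Sigma^{1/2}E\,\Sigma^{1/2},\qquad \Delta'=A^\dagger FA,\qquad A=\Sigma^{1/2}\sigma'^{-1/2}. \tag{8}$$

It remains to compute $\ln\sigma'$ and $A$. The next proposition does so at a cost that is polynomial in the *logarithm* of the condition number of $\Sigma$.

**Proposition 1.** Let $\eta\le E\le N$ and $\sigma'=\Sigma^{1/2}E\Sigma^{1/2}$. Suppose that $\Sigma$ and $\sigma'$ have their spectra in $[e^{-L},1]$, where $1\le L\le\mathrm{poly}(N)$. Let $\mathrm{poly}(N)$-encodings of $\ln\Sigma$ and $E$ be given, with error $\varepsilon$ and $a\le\mathrm{poly}(N)$ ancillas.

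Then $\ln\sigma'$ and $A=\Sigma^{1/2}\sigma'^{-1/2}$ have $\mathrm{poly}(N)$-encodings with error $\mathrm{poly}(N)(\varepsilon+2^{-N})$. They use $\mathrm{poly}(N)$ calls and other gates, and $O(a+\log N)$ ancillas.

*Proof.* For $y\in\mathbb R$, define
$$c_y=(1+e^{-y}\Sigma)^{-1/2},\qquad s_y=(1+e^{y}\Sigma^{-1})^{-1/2},\qquad \Gamma_y=c_y^2+s_yEs_y .$$
Since $c_y^2+s_y^2=1$, we have
$$\eta\le\Gamma_y\le N\quad\text{for every }y.$$
Moreover, $\Sigma^{1/2}=(\Sigma+e^y)^{1/2}s_y$ and $e^{y/2}=(\Sigma+e^y)^{1/2}c_y$. Hence
$$\sigma'+e^y=(\Sigma+e^y)^{1/2}\,\Gamma_y\,(\Sigma+e^y)^{1/2}.$$
Inverting this identity gives
$$e^y(\sigma'+e^y)^{-1}=c_y\Gamma_y^{-1}c_y,\qquad e^{y/2}\,\Sigma^{1/2}(\sigma'+e^y)^{-1}=s_y\Gamma_y^{-1}c_y. \tag{9}$$
Every factor on the right has polynomially bounded norm, whatever the scale $e^y$.

For $t\in[e^{-L},1]$ we have
$$t^{-1/2}=\frac1\pi\int_{\mathbb R}\frac{e^{y/2}}{t+e^y}\,dy,\qquad \ln t=\int_{\mathbb R}\Big(\frac{e^y}{1+e^y}-\frac{e^y}{t+e^y}\Big)dy .$$
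Both integrands are analytic for $|\mathrm{Im}\,y|\le1$ and decay exponentially there. Along horizontal lines in this strip, their moduli have integrals $O(t^{-1/2})$ and $O(L)$, respectively. The trapezoidal rule with step $1/N$ therefore has errors $O(t^{-1/2}e^{-2\pi N})$ and $O(Le^{-2\pi N})$ [25, Theorem 5.1].

Keep only the nodes in
$$\mathcal Y=\{y\in N^{-1}\mathbb Z:\ |y|\le L+2N\}.$$
The discarded terms contribute $O(t^{-1/2}e^{-N})$ and $O(e^{-2N})$, respectively.

Apply these two quadratures to the eigenvalues of $\sigma'$, and multiply the first on the left by $\Sigma^{1/2}$. Its error is relative, so it becomes $O(\|A\|e^{-N})$. Also $\|A\|\le\eta^{-1/2}$, because $\eta\Sigma\le\sigma'$. By (9), up to errors of norm $\mathrm{poly}(N)2^{-N}$,
$$A\approx\frac1{\pi N}\sum_{y\in\mathcal Y}s_y\Gamma_y^{-1}c_y,\qquad \ln\sigma'\approx\frac1N\sum_{y\in\mathcal Y}\Big(\frac{e^y}{1+e^y}-c_y\Gamma_y^{-1}c_y\Big). \tag{10}$$

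Lemma 1(a), applied to $\ln\Sigma-y$, encodes $c_y$ and $s_y$. Products and a sum then encode $\Gamma_y$, and Lemma 1(b) encodes $\Gamma_y^{-1}$. Further products and a linear combination of $|\mathcal Y|=\mathrm{poly}(N)$ terms encode the right sides of (10).

These operations are nested to a constant depth. Each multiplies the number of calls and the error by at most $\mathrm{poly}(N)$. Each product has a constant number of factors, which gives the ancilla bound. ∎

### C. The decoder

**Theorem 2.** Let $W$ be a binary cq channel with output dimension at most $N$. For every $i$, there is a circuit of size $N^{O(\log N/\log\log N)}$ on $\mathrm{poly}(N)$ qubits with the following property. For a uniform $u^{1:N}$, given $u^{1:i-1}$ and the $N$ channel outputs, it estimates $u^i$ with error probability at most
$$Z(W_N^{(i)})+N^{-3}.$$
Consequently, the polar code with any information set $\mathcal I$ has a decoder of size $N^{O(\log N/\log\log N)}$ on $\mathrm{poly}(N)$ qubits. Its error probability, averaged over the message and the frozen bits, is at most
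$$4\sum_{i\in\mathcal I}\big(Z(W_N^{(i)})+N^{-3}\big).$$

The proof is in Appendix C. It applies Proposition 1 in $O(\log N/\log\log N)$ stages.

## V. Achieving the Holevo Capacity

We pass to larger alphabets by multilevel coding, as in [1]. A nonuniform input distribution is produced by Gallager's many-to-one labeling [26].

**Proposition 2.** Let the labels $x_{1:r}\in\{0,1\}^r$ index states in dimension $d$, where $2^rd\le N$. Let $J$ be the Holevo information for a uniform label. There is a multilevel polar code of length $N$ and rate at least $J-rN^{-\mu}$, with a decoder of size $N^{O(\log N/\log\log N)}$ on $\mathrm{poly}(N)$ qubits.

When the message and the frozen bits are uniform, the $N$ transmitted labels are independent and uniform, and the error probability is at most $1/(2N)$.

*Proof.* Let $W_t$ be the binary cq channel from $x_t$ to the pair formed by $x_{1:t-1}$ and the quantum output, with the remaining bits uniform. Its output dimension is at most $N$. The chain rule gives $\sum_tI(W_t)=J$.

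At level $t$, use the information set supplied by Theorem 1 for $W_t$. This gives the stated rate. Since $G_N$ is invertible, uniform information and frozen bits produce independent uniform labels. Thus level $t$ sees exactly $N$ independent uses of $W_t$.

Decode the levels in order, using the tests of Theorem 2. The union bound over all the tests gives error probability at most $4rN(2^{-N^\beta}+N^{-3})\le1/(2N)$. ∎

**Theorem 3.** Consider a cq channel with finite input alphabet $\mathcal X$, output dimension $d$ and Holevo capacity $\chi$. For every sufficiently large power of two $N$, there is a code of length $N$ with
$$\text{rate}\ \ge\ \chi-N^{-\mu/2},\qquad \text{average error probability}\ \le\ 1/N.$$
Its encoder is classical and has size $\mathrm{poly}(N)$. Its decoder has size $N^{O(\log N/\log\log N)}$ and uses $\mathrm{poly}(N)$ qubits.

*Proof.* Let $r=\lfloor\frac12\log N\rfloor$. Round a capacity-achieving distribution to multiples of $2^{-r}$, and realize it as the image of a uniform $r$-bit label. The rounding moves the distribution by $O(|\mathcal X|N^{-1/2})$. By the continuity of entropy, $J\ge\chi-O(N^{-1/2}\log N)$.

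Apply Proposition 2, and fix frozen bits that do at least as well as the average. ∎

Taking $N=\mathrm{poly}(1/\epsilon)$ gives the bounds stated in the abstract.

*Remark 2.* The information sets can be found by a quantum computation of the same order of complexity. Run each test $\mathrm{poly}(N)$ times on simulated channel outputs, so as to estimate its error probability to within $N^{-3}$. Keep the indices whose estimate is at most $3N^{-3}$. With high probability, all the indices of Theorem 1 are kept, and every kept index has error probability at most $4N^{-3}$.

**Corollary 1.** For the same channels and all large $n$, there are codes of length $n$ with rate $\chi-2^{-\Omega(\sqrt{\log n\log\log n})}$ and average error probability at most $e^{-\sqrt n}$. Their encoders and decoders have size $\mathrm{poly}(n)$.

*Proof.* Assume $\chi>0$. Choose $\log N=\Theta(\sqrt{\log n\log\log n})$, so that the decoder of Theorem 3 has size $\mathrm{poly}(n)$.

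Use $m=\lfloor n/N\rfloor$ inner blocks, and regard their messages as the symbols of a Reed–Solomon code with redundancy $\lceil4m/N\rceil$. The symbol alphabet has size $2^{\Omega(N)}\ge m$, so this code exists.

Add an independent uniform shift, known to both ends, to each symbol. The inner errors are then independent, each with probability at most $1/N$. More than $2m/N$ of them occur with probability at most $e^{-m/(3N)}\le e^{-\sqrt n}$. Fix shifts that do at least as well as the average. The additional rate loss is $O(1/N)$. ∎

## VI. The Thermal-Noise Bosonic Channel

After the attenuation is absorbed into the input amplitude $z\in\mathbb C$, a coherent state sent through the thermal-noise channel arrives as
$$\rho_z=\int_{\mathbb C}\frac{e^{-|z'-z|^2/\nu}}{\pi\nu}\,|z'\rangle\langle z'|\,d^2z' .$$
Here $\nu>0$ is the mean number of noise photons. With a budget of $\bar n>0$ received signal photons per use, the classical capacity is [27]
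$$C_{\rm th}=g(\bar n+\nu)-g(\nu),\qquad g(x)=(x+1)\log(x+1)-x\log x.$$

The output is a mixture of coherent states over a *classical* Gaussian test channel. The flatness bound (4) therefore applies directly.

**Theorem 4.** Fix $\nu,\bar n>0$. For every sufficiently large power of two $N$, there is a code of length $N$ with rate at least $C_{\rm th}-N^{-\mu/2}$ and average error probability at most $1/N$. Every codeword satisfies $\sum_k|z^k|^2\le N\bar n$.

The receiver first transfers the lowest $\lceil\log^4N\rceil$ photon-number levels of each mode to qubits. It then runs a circuit of size $N^{O(\log N/\log\log N)}$.

The proof is in Appendix D.

## VII. Concluding Remarks

We have shown that cq polar codes need only polynomial block length, and that randomized rounding decodes them in quasi-polynomial time for arbitrary mixed outputs. The main step is identity (9), which expresses every resolvent of the conditioned state through well-conditioned operators.

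Our decoder falls short of polynomial size because each stage calls the previous one $\mathrm{poly}(N)$ times. Whether the Holevo capacity of a general cq channel can be approached within $\epsilon$ using $\mathrm{poly}(1/\epsilon)$ gates remains open.

## Appendix A: Proof of Lemma 1

We first prove a general statement. Let $f$ be real on $\mathbb R$, and analytic with $|f|\le\mathrm{poly}(N)$ in a strip $|\mathrm{Im}\,w|\le1/\mathrm{poly}(N)$. Put $M=\sup_{\mathbb R}|f|+2^{-N}$. We claim that $f(X)$ has a $2M$-encoding with the stated cost and error, and an $M$-encoding if $f$ is odd.

The function $x\mapsto f(\alpha x)$ is analytic and polynomially bounded in a Bernstein ellipse of parameter $1+1/\mathrm{poly}(N)$. Its Chebyshev series can therefore be truncated at degree $\mathrm{poly}(N)$, giving a polynomial $p$ within $2^{-N}$ of it on $[-1,1]$. The Chebyshev coefficients of $p$ are at most $2M$ in modulus, and $p$ is odd if $f$ is.

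Average the given encoding with its adjoint. The result exactly encodes a Hermitian $\tilde X$ with $\|\tilde X\|\le\alpha$ and $\|\tilde X-X\|\le\varepsilon$. Apply the result quoted in Section II-B to the even and odd parts of $p/M$. This exactly encodes $p(\tilde X/\alpha)$ with the claimed normalization.

Let $\mathsf T_k$ and $\mathsf U_k$ be the Chebyshev polynomials of the first and second kind. For Hermitian contractions $B$ and $B'$, the three-term recurrence gives
$$\mathsf T_k(B)-\mathsf T_k(B')=\mathsf U_{k-1}(B)(B-B')+2\sum_{j=1}^{k-1}\mathsf U_{k-1-j}(B)\,(B-B')\,\mathsf T_j(B').$$
Since $\|\mathsf U_j(B)\|\le j+1$, the left side has norm at most $k^2\|B-B'\|$. Hence $\|p(\tilde X/\alpha)-p(X/\alpha)\|\le\mathrm{poly}(N)\varepsilon$, and the claim follows.

We now choose $f$ in each case.

(a) The functions $(1+e^{\pm w})^{-1/2}$ are analytic and bounded by $1$ for $|\mathrm{Im}\,w|\le1$.

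(b) Take $f(w)=(1-e^{-\kappa w^2})/w$ with $\kappa=N/\eta^2$. This function is entire, and it is $O(\sqrt\kappa)$ for $|\mathrm{Im}\,w|\le\kappa^{-1/2}$. On $[\eta,\infty)$ it differs from $1/w$ by at most $e^{-N}/\eta$.

(c) Take the odd function
$$f(w)=w\exp\!\big(-(w/(1+\eta))^{2m}\big),\qquad m=N/\eta.$$
On $[-1,1]$ it differs from $w$ by at most $(1+\eta)^{-2m}\le2^{-N}$. On $\mathbb R$ it is bounded by $1+\eta$.

It is also bounded by a constant for $|\mathrm{Im}\,w|\le1/(4m)$. Indeed, if $|\mathrm{Re}\,w|\le1$, the exponent has modulus at most $1$. Otherwise $w^{2m}$ has argument in $[-\frac12,\frac12]$, so the exponential decays. ∎

## Appendix B: Proof of Theorem 1

Put $\varphi(x)=\sqrt{x(1-x)}$ and $\delta=1/800$. Let $I'$ be the Holevo information after two uniformly random polarization steps. We first show that
$$\mathbb E\,\varphi(I')\le\gamma\,\varphi(I) \tag{11}$$
for a universal constant $\gamma\in(\frac14,1)$.

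*The ends.* By (1), (3) and $T(W^-)=T^2$,
$$H(W^{++})\le2Z^4\le8H^2,\qquad I(W^{--})\le T^4\le4I^2.$$
Suppose that $H\le\delta$. One of the four descendants then has conditional entropy at most $H/100$. The conditional entropies of the other three sum to at most $4H$. By Cauchy–Schwarz,
$$\mathbb E\,\varphi(I')\le\Big(\frac1{40}+\frac{\sqrt3}2\Big)\sqrt H\le0.9\,\varphi(I).$$
The case $I\le\delta$ is symmetric.

*The middle.* Suppose that $\delta\le I\le1-\delta$. Consider the symmetrized channel that outputs a uniform bit $b$ together with $\rho_{x\oplus b}$. It has the same $I$ and $Z$ as $W$.

Let $J_k$ be the Holevo information of $k$ uses of this channel with a common input. Then $J_1=I$ and $J_2=I(W^+)$. Writing $B_1,B_2,\dots$ for the outputs and $X$ for the input,
$$J_{k+1}-J_k=S(B_{k+1}\mid B_1\cdots B_k)-S(B_1\mid X).$$
By strong subadditivity, these increments are nonincreasing in $k$.

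By (1), $Z\le\sqrt{1-\delta^2}$ and $J_k\ge1-2Z^k$. So a universal $k$ gives $J_k\ge1-\delta/2$, and therefore
$$I(W^+)-I\ge\theta:=\frac{\delta}{2k}.$$
The variance of $I'$ is thus at least $\theta^2$. Since $\varphi''\le-2$ and $\varphi\le\frac12$,
$$\mathbb E\,\varphi(I')\le\varphi(I)-\theta^2\le(1-2\theta^2)\,\varphi(I).$$
This proves (11).

*Iteration.* Let $I_m,H_m,Z_m$ be the parameters after $m$ random steps. A single step does not increase $\mathbb E\varphi$, by concavity. Hence (11) gives
$$\mathbb E\,\varphi(I_m)\le t:=2^{-am}$$
for a universal $a\in(0,1]$. For large $m$, Markov's inequality yields $\mathbb P(t<H_m<1-t)\le\sqrt{2t}$. Since $\mathbb EI_m=I$, it follows that
$$\mathbb P(H_m\le t)\ge I-3\sqrt t .$$
On this event, $Z_m\le\sqrt{2t}$.

Write $\log N=m+m'$ with $m=\lceil\log N/(1+a/4)\rceil$. Then $m'\le am/4$ and $m'=\Omega(\log N)$. On the event above, $2^{m'}Z_m\le\frac12$ for large $N$.

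During the last $m'$ steps, follow the quantity $2^{j}Z$, where $j$ is the number of steps remaining. By (3), a minus step does not increase it, and a plus step reduces it to at most its square.

By Hoeffding's inequality, there are at least $m'/4$ plus steps except with probability $e^{-m'/8}$. In that case the final value of $Z$ is at most $2^{-2^{m'/4}}$. Choosing $\mu$ and $\beta$ small enough completes the proof. ∎

## Appendix C: Proof of Theorem 2

Write $N=\ell_1\cdots\ell_K$, where the $\ell_k$ are powers of two with $2\le\ell_k\le\log N$ and $K=O(\log N/\log\log N)$. Embed the channel output in $q$ qubits, with $2^q\le2N$.

Let $\tilde W_0$ have outputs $(1-\eta)\rho_x+\eta2^{-q}\,1$. Obtain $\tilde W_k$ from $\tilde W_{k-1}$ by the surrogate transform (7), using the index that leads to $W_N^{(i)}$. Classical outputs of earlier stages are treated as qubits. Denote the operators representing $\tilde W_k$ by $\sigma_k$ and $\Delta_k$.

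*Distance to the true channel.* Let $\delta_k$ be the larger of the two variational distances between the outputs of $\tilde W_k$ and those of the corresponding true synthetic channel. Telescoping the tensor product in (2) gives
$$\delta_k\le\ell_k\delta_{k-1}+\eta,\qquad\delta_0\le\eta.$$
Hence $\delta_K\le2N\eta$.

*Spectral range.* We have $\sigma_0\ge\eta/(2N)$. Suppose that $\sigma_{k-1}\ge e^{-L_{k-1}}$. At stage $k$ we then have $\Sigma\ge e^{-\ell_k(L_{k-1}+1)}$ and $\sigma_k\ge\eta\Sigma$. We may therefore take
$$L_k=\ell_k(L_{k-1}+1)+\ln(1/\eta).$$
This gives $L_k=O(N\log N)$ for all $k$. Proposition 1 thus applies at every stage with $L=N^2$.

*The circuits.* We construct $(1+2\eta)$-encodings of $L^{-1}\ln\sigma_k$ and $\Delta_k$ by induction on $k$. For $k=0$, they are unitaries on $q+1$ qubits, which can be implemented exactly with $\mathrm{poly}(N)$ gates.

At stage $k$, the operator $\ln\Sigma$ is a scalar plus $\ell_k$ copies of $\ln\sigma_{k-1}$, each acting on one tensor factor. Formula (6) has at most $2^{\ell_k}\le N$ terms. Each is the product of a projector and $\ell_k$ factors $1\pm\Delta_{k-1}$, and has normalization at most $3^{\ell_k}\le N^2$. So $\ln\Sigma$, $E$ and $F$ have $\mathrm{poly}(N)$-encodings.

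Proposition 1 and (8) now encode $\ln\sigma_k$ and $\Delta_k$. The operators $L^{-1}\ln\sigma_k$ and $\Delta_k$ have norm at most $1$, so Lemma 1(c) restores the normalization $1+2\eta$.

Because the normalization is restored, the exponents in all the polynomial bounds are the same at every stage. The size $m_k$, the error $\varepsilon_k$ and the ancilla count $a_k$ satisfy
$$m_k\le\mathrm{poly}(N)\,m_{k-1},\qquad \varepsilon_k\le\mathrm{poly}(N)(\varepsilon_{k-1}+2^{-N}),\qquad a_k=O(\ell_ka_{k-1}+\log N).$$
Theref, for large $N$,
$$m_K\le N^{O(K)},\qquad \varepsilon_K\le N^{O(K)}2^{-N}\le\eta,\qquad a_K\le N^2 .$$
The polynomial ancilla bound required by Lemma 1 and Proposition 1 therefore holds throughout.

*One bit.* The final circuit exactly encodes, with normalization $1+2\eta$, a Hermitian operator $\tilde\Delta$ within $\eta$ of $\Delta_K$. A Hadamard test on this circuit measures the effects
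$$\frac12\Big(1\pm\frac{\tilde\Delta}{1+2\eta}\Big).$$
They are within $2\eta$ of the pretty good measurement of $\tilde W_K$.

By Lemma 2 and (1), the error probability on the true synthetic channel is at most
$$
\begin{aligned}
1-T(\tilde W_K)+2\eta+\delta_K&\le1-T(W_N^{(i)})+2\eta+3\delta_K\\
&\le Z(W_N^{(i)})+8N\eta\\
&\le Z(W_N^{(i)})+N^{-3}.
\end{aligned}
$$

*The whole block.* For each $i\in\mathcal I$ in turn, the decoder prepares the classical registers from its earlier decisions and the frozen bits. It runs the test with fresh ancillas, measures the control qubit, and then reverses the test circuit.

This is a projective measurement on the channel outputs and the ancillas. Decoding succeeds when all the projections associated with the true $u^{1:N}$ are passed. Apply the quantum union bound for each $u^{1:N}$ and average over $u^{1:N}$. This gives the stated block error probability. ∎

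## Appendix D: Proof of Theorem 4

Put $\bar n'=\bar n-N^{-1/8}$. Draw the real and imaginary parts of $z$ independently from $D_{\zeta\mathbb Z,s}$, with $\zeta=1/\log N$ and $s^2=\bar n'/2$.

By (4), the sum of $z$ and the channel noise is within $N^{-\omega(1)}$ of a complex Gaussian with mean energy $\bar n'+\nu$. Forming a mixture of coherent states does not increase variational distance. So the average output is within $N^{-\omega(1)}$ of the thermal state of entropy $g(\bar n'+\nu)$. Each individual output $\rho_z$ has entropy $g(\nu)$.

We now make three truncations.

1. Condition on $|z|\le\log N$. This moves the input distribution by $N^{-\omega(1)}$, does not increase its mean energy, and leaves $O(\log^4N)$ points.
2. Round the probabilities to multiples of $2^{-r}$, with $r=\lfloor\frac12\log N\rfloor$. This moves the distribution by $O(N^{-1/2}\log^4N)$. The mean energy is then at most $\bar n'+O(N^{-1/2}\log^6N)$.
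3. At the receiver, test whether the photon number is below $d=\lceil\log^4N\rceil$, and replace the state by the vacuum if it is not.

For the third step, note that the noisy amplitude is at most $2\log N$ except with probability $N^{-\omega(1)}$. Given that amplitude, the photon number is Poisson with mean at most $4\log^2N$. So the test fails with probability $N^{-\omega(1)}$, and by the gentle measurement lemma each output moves by $N^{-\omega(1)}$.

All the states involved have mean photon number at most $\bar m=O(\log^2N)$. If two such states are within variational distance $\delta\le\frac12$, their entropies differ by at most $2\delta\,g(\bar m/\delta)+h(\delta)$, where $h$ is the binary entropy [28, Lemma 15]. The truncated ensemble therefore has Holevo information
$$J\ge g(\bar n'+\nu)-g(\nu)-O(N^{-1/2}\log^5N)=C_{\rm th}-O(N^{-1/8}).$$
Since $2^rd\le N$, Proposition 2 applies. As $\mu\le1/8$, the resulting rate is at least $C_{\rm th}-N^{-\mu/2}$.

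For a uniform message and uniform frozen bits, the energies $|z^k|^2$ are independent. They lie in $[0,\log^2N]$ and have mean at most $\bar n-\frac12N^{-1/8}$. By Hoeffding's inequality, their sum exceeds $N\bar n$ with probability at most $1/(2N)$.

In that event, let the encoder send the vacuum, and count it as an error. The total error probability is at most $1/N$, and some choice of frozen bits attains this bound. ∎
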